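\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\calb}{\mathcal B}
\newcommand{\calh}{\mathcal H}
\newcommand{\caln}{\mathcal N}
\newcommand{\calo}{\mathcal O}
\newcommand{\calq}{\mathcal Q}
\newcommand{\cals}{\mathcal S}
\newcommand{\calt}{\mathcal T}
\newcommand{\calv}{\mathcal V}
\newcommand{\calx}{\mathcal X}
\newcommand{\bfun}{\mathbf 1}
\newcommand{\git}{/\!\!/}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
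\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Orb}{O}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Av}{Av}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\title[The fundamental lemma implies transfer]{On the comparison of relative trace formulae: the fundamental lemma implies transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A comparison of trace formulae needs two local inputs, the fundamental lemma and smooth transfer. For endoscopy of reductive groups, Waldspurger showed that the first implies the second. We prove a relative version of his theorem for a general class of smooth affine varieties with a reductive group action: the fundamental lemma for the unit element at almost all places implies smooth transfer at every finite place. Both stable and endoscopic comparisons are allowed. We assume that the varieties are strongly tempered and generically free, or else that certain nilpotent distributions vanish, and we show that some such assumption is necessary.

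As applications, we obtain endoscopic transfer for unitary Friedberg--Jacquet periods, transfer between inner forms for symplectic periods, and a new proof of Jacquet--Rallis transfer.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

To compare two relative trace formulae (RTFs), one must match their orbital integrals at every place. At almost all places this is the \emph{fundamental lemma}, an identity between two explicit functions. At the remaining places one needs \emph{smooth transfer}, the assertion that every test function on one side matches some function on the other. For the Arthur--Selberg trace formula, a theorem of Waldspurger \cite{Wal} reduces the second problem to the first.

In the relative setting, transfer has been treated one comparison at a time. W.~Zhang \cite{Zh14} proved it for the Jacquet--Rallis comparison, using partial Fourier transforms special to that case. C.~Zhang \cite{CZh} adapted Waldspurger's method to the Guo--Jacquet comparison. Leslie \cite{Les22,Les25} proved the endoscopic fundamental lemma for $\U(2n)/\U(n)\times\U(n)$, conjectured the corresponding transfer, and predicted that the reductions of classical endoscopy would have counterparts for many symmetric spaces. The theory of relative endoscopy has since grown \cite{Les24,HL}, but the lack of transfer remains a source of the local hypotheses in its global applications \cite{LXZ}. The closest general result known to us is that of Kazhdan and Polishchuk \cite{KP03}, who extended Waldspurger's theorem on stability and the Fourier transform to a class of representations.

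In this paper we deduce transfer from the fundamental lemma by an argument that uses neither a classification nor a formula for the transfer factor.

\subsection{Comparisons}
Let $k$ be a number field. The geometric side of the RTF attached to reductive subgroups $H_1,H_2\subset G_0$ is governed by the action of $H_1\times H_2$ on $G_0$. Every Luna slice of this action has an invariant non-degenerate quadratic form. We call a smooth affine $G$-variety $X$ with this property \emph{orthogonal}.

A \emph{comparison} consists of two orthogonal varieties $X$ and $X'$ with connected generic stabilizers, a finite map $\nu:X'\git G'\to X\git G$, and transfer factors. The latter are built from Hecke characters of semi-invariant functions and from a Brauer class, which plays the role of the endoscopic character $\kappa$. Test functions live on all pure inner forms at once.

We call a comparison \emph{admissible} over a completion $F$ if $\nu$ is homogeneous in suitable slice coordinates, every regular stable orbit of $X'$ has an $F$-point, and there are enough elliptic points. The first condition is automatic for Galois twists and for endoscopic symmetric spaces (Propositions \ref{Prop: twists} and \ref{Prop: symmetric}). The other two are vacuous for generically free actions. Section \ref{Section: prelim} gives the precise definitions.

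\subsection{Main results}
For a representation $V$ and a cocharacter $\lambda$, let $\rho_V(\lambda)$ be the sum of the absolute values of the weights of $\lambda$ on $V$. We say that $X$ is \emph{strongly tempered} if every slice $(G_x,N_x)$ over $\overline k$ satisfies
\begin{equation}\label{eqn: tempered}
\rho_{N_x}(\lambda)>\rho_{\fg_x}(\lambda)\quad\text{for every non-trivial cocharacter $\lambda$ of $G_x$.}
\end{equation}
A non-zero equivariant distribution on the non-trivial part of a slice is \emph{exceptional} if it is supported on the null cone and fixed by the Weil representation of $\Mp_2(F)$.

\begin{Thm}\label{Thm: main}
Let $(X,X')$ be a comparison over $k$ which is admissible over a $p$-adic completion $F$. Assume that the fundamental lemma for the unit element holds, up to scalars, at almost all places of every finite extension of $k$. Suppose that either
\begin{enumerate}[(a)]
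\item both varieties are generically free and strongly tempered, or
\item no slice of $X$ over $F$ carries an exceptional distribution.
\end{enumerate}
Then every test function on $X$ over $F$ has a smooth transfer to $X'$.
\end{Thm}

There is no restriction on $p$ or on ramification. The theorem becomes false if equality is allowed in \eqref{eqn: tempered}; see Section \ref{Section: counterexample}.

For Galois twists the statement is especially simple. Suppose that the action of $G$ extends to a reductive group $\widetilde G\rhd G$ acting trivially on $X\git G$. Twisting by a class in $H^1(k,\widetilde G)$ gives a pair $(G',X')$ with the same quotient, which we call a \emph{twist} of $(G,X)$.

\begin{Thm}\label{Thm: twists}
Let $X$ be orthogonal, generically free and strongly tempered, and let $X'$ be any twist of $X$. Equip both with transfer factors given by unitary Hecke characters of semi-invariants. If the fundamental lemma holds as in Theorem \ref{Thm: main}, then $X$ and $X'$ have the same space of orbital integrals at every finite place.
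\end{Thm}

In particular, the transfer theorem of \cite{Zh14} follows from the fundamental lemma of Yun and Gordon \cite{Yun}. Case (b) has the following unconditional consequences.

\begin{Thm}\label{Thm: applications}
Let $F$ be a $p$-adic field.
\begin{enumerate}
\item For every quadratic extension $E/F$ and every elliptic relative endoscopic datum, endoscopic transfer exists for all test functions on $\U(2n)/\U(n)\times\U(n)$, as conjectured in \cite{Les22}.
\item Let $D$ be the quaternion division algebra over $F$. The symmetric spaces $\GL_{2n}/\Sp_{2n}$ and $\GL_n(D)/\U_n(D)$ have the same space of stable orbital integrals.
\end{enumerate}
\end{Thm}

We do not treat archimedean transfer, periods with a unipotent integration, or disconnected generic stabilizers.

\subsection{The proof of Theorem \ref{Thm: main}}
As in \cite{Wal}, we descend to a linear problem and show that matching commutes with the Fourier transform. The descent of the fundamental lemma in \cite{Les22} uses a topological Jordan decomposition, constructed there for symmetric spaces. At almost all places, Luna's theorem and a point count on curves replace it for any smooth affine variety.

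The central step is Theorem \ref{Thm: Weil}: in the linear setting, the fundamental lemma forces matching to be preserved by $\Mp_2(F)$. No temperedness is needed here. We view the geometric side of the RTF as a theta series, as W.~Zhang does in \cite{Zh21}. Invariance under $\SL_2(k)$ moves an element of $\Mp_2(F)$ to the unramified places. There the Iwasawa decomposition expresses its effect on the unit function by operations that visibly preserve matching. This avoids the germ expansions and stationary phase estimates of \cite{Wal,KP03,CZh}. The Weil representation was used in the opposite direction, to deduce fundamental lemmas, in \cite{KV,BP}.

It follows by induction that $\Mp_2(F)$ acts trivially on test functions modulo transferable ones. In case (b) this ends the proof, as in \cite{Zh14}. In case (a) we do not know that exceptional distributions vanish. We show instead that a square-integrable function which differs from its dilate by an orbital integral is itself an orbital integral (Proposition \ref{Prop: saturation}). The proof decomposes the Weil representation by depth. It draws on the convexity arguments of \cite{Kempf,MP} and on the phase space tilings of time-frequency analysis \cite{Thiele}.

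\subsection{Outline}
Section \ref{Section: prelim} sets up comparisons, and Section \ref{Section: descent} descends them to slices. Section \ref{Section: Weil} contains the global argument and Section \ref{Section: depth} the depth decomposition. We prove Theorem \ref{Thm: main} in Section \ref{Section: proof}, and Theorems \ref{Thm: twists} and \ref{Thm: applications} in Section \ref{Section: applications}.

\section{Preliminaries}\label{Section: prelim}

\subsection{Invariant theory}
All fields have characteristic zero, and reductive groups may be disconnected. Let a reductive group $G$ act on a smooth, geometrically irreducible affine variety $X$. Write $\pi:X\to\fc=X\git G$ for the quotient and $\calx=[X/G]$ for the quotient stack. A $K$-point of $\calx$ is a $G_t(K)$-orbit in $X_t(K)$, where $(G_t,X_t)$ is the pure inner form attached to some $t\in H^1(K,G)$.

Let $x$ be a semi-simple $K$-point, that is, one with closed orbit. Its \emph{slice} is the representation $N=N_x=T_xX/\fg x$ of $G_x$. Put $\caln=[N/G_x]$ and $\fc_N=N\git G_x$. Luna's theorem \cite{Luna}, \cite[Appendix A]{AG} provides an \'etale slice $\Sigma$ through $x$ and an equivariant map $\Sigma\to N$ such that $C=\Sigma\git G_x$ is a pointed \'etale neighborhood of both $\pi(x)\in\fc$ and $0\in\fc_N$, and
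\begin{equation}\label{eqn: Luna}
\calx\times_\fc C\cong[\Sigma/G_x]\cong\caln\times_{\fc_N}C.
\end{equation}
We call this a \emph{Luna chart}, and freely replace $C$ by smaller pointed \'etale neighborhoods.

Suppose that $X$ is orthogonal. Over the open Luna stratum of $\fc$, which we call the \emph{principal stratum}, the slices are trivial representations: otherwise the quadratic form on the non-trivial part would be a further invariant. Over this stratum, $\pi$ is therefore \'etale locally trivial and its fibers are single orbits.

\begin{Lem}\label{Lem: bounded}
Let $F$ be $p$-adic. If $x_j\in X(F)$ and $\pi(x_j)$ is bounded, then $g_jx_j$ is bounded for some $g_j\in G(F)$. The set $\pi(X(F))$ is closed, and each of its points is the image of a semi-simple point of $X(F)$.
\end{Lem}
\begin{proof}
Embed $X$ in a representation, fix a norm, and arrange that $|x_j|\le 2|gx_j|$ for all $g\in G(F)$, or else that $|x_j|\leq 1$. If $x_j$ is unbounded, a subsequence of rescalings converges to a non-zero $z$ in the null cone with $|z|\le2|gz|$ for all $g$. This contradicts the rational Hilbert--Mumford criterion \cite[Corollary 4.3]{Kempf}. Closedness follows, and the same criterion gives the last claim.
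\end{proof}

\subsection{Transfer factors}
For a connected reductive group $M$ over an algebraically closed field, we identify $H^2(BM,\mu_e)=\Hom(\pi_1(M),\zz/e)$ with $Z(\widehat M)[e]$.

\begin{Def}\label{Def: weighted}
Let $B$ be a geometrically irreducible $k$-variety. A \textbf{weighted variety} over $B$ is an orthogonal $G$-variety $X$ with the following data.
\begin{enumerate}
\item A finite \'etale map $\nu:B\to U$ onto a dense open subset of the principal stratum. The stabilizers $M_x$ of points of $X_U=\pi^{-1}(U)$ are required to be connected.
\item An induced torus $T$, a homomorphism $\delta:G\to T$, a morphism $P:X_U\to T$ with $P(gx)=\delta(g)P(x)$, and a quasi-character $\chi$ of $T(k)\backslash T(\A)$. We put $\eta=\chi\circ\delta$.
\item A class $\alpha\in H^2(\calx\times_\fc B,\mu_e)$, with $e$ even. For a geometric point $b$ and a point $x$ over $\nu(b)$, it restricts to an element $\kappa(b)\in Z(\widehat M_x)[e]$. We require $\kappa$ to be injective on each geometric fiber of $\nu$.
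\end{enumerate}
\end{Def}

The last requirement says that a point of $B$ is determined by a stable orbit and an endoscopic character. It is vacuous when $\nu$ is an isomorphism. Under a finite extension of $k$, we compose $\chi$ with the norm.

Let $K$ be a completion of $k$. The space of test functions is
\[
\cals(X,K)=\bigoplus_{t\in H^1(K,G)}\cals(X_t(K)),
\]
where $\cals$ denotes Schwartz--Bruhat functions. Since $H^1(K,T)=1$, the map $P$ twists to a $T$-valued map on each $X_{t,U}$, well defined up to $T(K)$. We fix these maps and Haar measures on the groups $G_t(K)$; other choices only rescale the summands. We give $M_x(K)$ the Haar measure of the top form that generates over $\zz$ in a Chevalley model. This form is defined up to sign, so the measures are compatible with inner twisting and satisfy the product formula.

For $b\in B(K)$, set
\[
\Delta(x,b)=\chi(P(x))\exp(2\pi i\inv\alpha(x,b)),\qquad
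\Orb_b(f)=\sum_{x}\int_{G_t(K)/M_x(K)}f_t(gx)\Delta(gx,b)\,dg,
\]
where $x$ runs over the $K$-points of $\calx$ above $\nu(b)$. Let $B(K)^+$ be the open and closed set of $b$ for which there is such a point. The function $\Orb(f):b\mapsto\Orb_b(f)$ is smooth.

At almost every place $w$ the data have good reduction. The \emph{unit function} $\bfun_w$ is then the sum of the characteristic functions of the sets $X_t(\calo_w)$, for $t\in H^1(\calo_w,G)$. For these $t$ we twist $P$ integrally and give $G_t(\calo_w)$ volume $1$. If $G$ is connected, there is only one term.

\subsection{Comparisons}
\begin{Def}
A \textbf{pair} consists of weighted varieties $X$ and $X'$ over the same $B$, where $B=U'$, $\nu'=\mathrm{id}$ and $\alpha'=0$. Functions $f$ and $f'$ \textbf{match}, and $f'$ is a \textbf{transfer} of $f$, if $\Orb(f)=\Orb'(f')$ on $B(K)$. The pair satisfies the \textbf{fundamental lemma} if, for every finite extension of $k$ and almost all of its places $w$,
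\begin{equation}\label{eqn: FL}
\Orb(\bfun_w)=c_w\Orb'(\bfun'_w)\quad\text{for some }c_w\in\cc^\times.
\end{equation}
A pair is a \textbf{comparison} if $U$ is the principal stratum, $\nu$ extends to a finite map $\fc'\to\fc$ with $B=\nu^{-1}(U)$, and $\eta,\eta'$ are unitary.
\end{Def}

Consider a comparison and semi-simple $K$-points $x,x'$ with $\nu(\pi'(x'))=\pi(x)$. Write $N=Z\oplus V$ with $Z=N^{G_x}$; we call $V$ the \emph{non-trivial part} of the slice. A \emph{linear chart} at $(x,x')$ consists of Luna charts at $x$ and $x'$ and a decomposition $N'=Z\oplus V'$, with $G'_{x'}$ acting trivially on $Z$, such that
\begin{itemize}
\item on henselizations, the charts carry $\nu$ to $\mathrm{id}_Z\times\nu_1$, where $\nu_1:\fc_{V'}\to\fc_V$ commutes with the scaling action of $\Gm$;
\item there are invariant non-degenerate quadratic forms $q$ on $V$ and $q'$ on $V'$ with $q'=q\circ\nu_1$.
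\end{itemize}
Note that the centers of the groups $M_x$ and $M'_{x'}$ descend to group schemes over $B$. We call their cocharacters \emph{central cocharacters}.

\begin{Def}\label{Def: admissible}
A comparison is \textbf{admissible} over a $p$-adic completion $F$ if the following hold.
\begin{enumerate}
\item[(A1)] Linear charts exist at all $(x,x')$, over $F$ and over every finite extension of $k$ inside $F$.
\item[(A2)] Every point of $B(F)$ is the image of a point of $\calx'(F)$.
\item[(A3)] Every $b_0$ in the closure of $B(F)^+$ in $\fc'(F)$ has a pointed \'etale neighborhood $C'$ over $F$ with the following property: there are $b\in B(F)^+$ arbitrarily near $b_0$ at which every $F$-rational central cocharacter of either stabilizer extends over $B\times_{\fc'}C'$.
\end{enumerate}
\end{Def}

\subsection{Linear pairs and the Weil representation}
A pair is \emph{linear} if the varieties are representations $V,V'$ with invariant non-degenerate quadratic forms $q,q'$, the sets $U$ and $B$ are stable under scaling, $\nu$ commutes with scaling, and $q'=q\circ\nu$. A point of $B(F)^+$ is then called \emph{elliptic} if every $F$-rational central cocharacter of either stabilizer extends over $B_F$.

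Fix a non-trivial character $\psi$ of $k\backslash\A$. The metaplectic double cover $\Mp_2(K)$ of $\SL_2(K)$ acts on each $\cals(V_t(K))$ by the Weil representation $\omega$ of $q$, which commutes with $G_t(K)$ \cite{Weil}. The Weyl element acts by a multiple of the Fourier transform. The upper unipotent element $\mathbf n(\tau)$ and a lift $\mathbf m(y)$ of $\mathrm{diag}(y,y^{-1})$, for $y$ a square, act by
\[
\omega(\mathbf n(\tau))f(x)=\psi(\tau q(x))f(x),\qquad \omega(\mathbf m(y))f(x)=\pm|y|^{\dim V/2}f(yx),
\]
with a sign independent of $t$. At almost all places, $\SL_2(\calo_w)$ fixes $\bfun_w$.

\begin{Lem}\label{Lem: homogeneous}
For $y\in(K^\times)^e$ there is $\xi(y)\in\cc^\times$ such that for all $f$, $b$ and $\tau$,
\[
\Orb_b\big(\omega(\mathbf n(\tau)\mathbf m(y))f\big)=\xi(y)\,\psi(\tau q'(b))\Orb_{y\cdot b}(f).
\]
The same holds on $V'$ with a constant $\xi'(y)$.
\end{Lem}
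\begin{proof}
Scaling does not change stabilizers. A unit on $\Gm\times V_U$ is a power of $y$ times a unit on $V_U$, so $P(yx)/P(x)$ depends only on $y$. The class $\alpha(yx,y\cdot b)-\alpha(x,b)$ vanishes at $y=1$. By the K\"unneth formula it is a cup product with the Kummer class of $y$, so it vanishes on $e$-th powers.
\end{proof}

Finally, let $V\neq0$ be the non-trivial part of the slice at a semi-simple point $x\in\calx(F)$. An \emph{exceptional distribution} is a non-zero distribution on $V(F)$ which is $(G_x(F),\eta)$-equivariant, supported on the null cone, and invariant under $\Mp_2(F)$ for some invariant non-degenerate quadratic form.

\section{Descent to slices}\label{Section: descent}

Fix a comparison and a linear chart over $K$, where $K$ is $F$ or a number field. Put $b_0=\pi'(x')$. The origin is isolated in the cone $\nu_1^{-1}(0)$, so this fiber is a point and $\nu_1$ is finite. Let $U_1\subset\fc_V$ be the principal stratum and put $B_1=\nu_1^{-1}(U_1)$. Then $\nu_1$ is \'etale on $B_1$, and $B_1$ lies in the principal stratum of $\fc_{V'}$. Indeed, both statements hold near the origin and are invariant under scaling.

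\subsection{Descent of transfer factors}
\begin{Prop}\label{Prop: descendant}
There are transfer factors making $(V,V')$ a linear pair over $B_1$ with the following property. After shrinking the charts, $\alpha$ is the pullback of the class $\alpha_1$ of $V$, and $P=P_1P_2$, where $P_1$ is the function of $V$ and $P_2:C\to T$ equals $1$ at the base point. The same holds for $P'$.
\end{Prop}
\begin{proof}
Work first over $\overline K$, in the completed local ring of $N$ at $0$. The divisor of each coordinate of $P$ is supported on the complement of $Z\times V_{U_1}$. Its components are cut out by irreducible homogeneous polynomials on $V$, and these remain irreducible as power series. Thus $P=P_1P_2$, with $P_1$ a homogeneous rational function on $V$ and $P_2$ regular with $P_2(0)=1$. This factorization is unique. Hence it is defined over $K$, the function $P_1$ is equivariant, and $P_2$ is invariant.

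For $\alpha$ we use the contraction principle \cite{Springer}: for a $\Gm$-equivariant constructible sheaf on a cone, the cohomology of the cone equals that of its henselization at the vertex. Apply this to the higher direct images of $\mu_e$ under
\[
\caln\times_{\fc_N}(Z\times B_1)\longrightarrow\fc_{N'}.
\]
It shows that the germ of $\alpha$ extends to the source. By homotopy invariance, the extension is the pullback of a class $\alpha_1$ not involving $Z$.

Over a geometric generic point of the henselization of $\fc_N$, the fiber of $\mathrm{id}\times\nu_1$ is part of a fiber of $\nu$. So $\kappa$ is injective on this fiber. As $\kappa$ is a morphism of finite \'etale schemes over the connected base $U_1$, it is injective on all fibers.
\end{proof}

We call $(V,V')$ the \emph{descendant} at $b_0$. By scaling, it inherits (A2). The contraction principle in degree zero shows that central cocharacters over $B\times_{\fc'}C'$ extend over $Z\times B_1$. So (A3) at $b_0$ gives the descendant an elliptic point.

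\subsection{Descent of orbital integrals}
The chart identifies a neighborhood of $b_0$ in $\fc'(F)$ with a neighborhood of $0$ in $Z(F)\times\fc_{V'}(F)$. We pull the transfer factors of $V$ back to $N$.

\begin{Lem}\label{Lem: germs}
There is a neighborhood of $b_0$ on which the functions $\Orb(f)$, $f\in\cals(X,F)$, are exactly the functions $\Orb(f_0)$, $f_0\in\cals(N,F)$. The same holds for $X'$ and $N'$.
\end{Lem}
\begin{proof}
Take a small compact open neighborhood $\Omega$ of the base point in $C(F)$ on which $\chi\circ P_2=1$. By \eqref{eqn: Luna}, the part of $X_t(F)$ above $\Omega$ is the disjoint union of the spaces $G_s(F)\times^{G_{x,s}(F)}\Sigma_s(F)_\Omega$, for $s\in H^1(F,G_x)$ mapping to $t$. Moreover $\Sigma_s(F)_\Omega=N_s(F)_\Omega$. A test function $\phi$ on $G_s(F)\times\Sigma_s(F)_\Omega$ defines
\[
f(gz)=\int_{G_{x,s}(F)}\phi(gh^{-1},hz)\,dh,\qquad f_0(z)=\int_{G_s(F)}\phi(g,z)\eta(g)\,dg.
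\]
Both maps $\phi\mapsto f$ and $\phi\mapsto f_0$ are surjective. By Fubini's theorem, $\Orb(f)=\Orb(f_0)$ up to a constant depending only on $s$.
\end{proof}

\subsection{Descent of the fundamental lemma}
\begin{Prop}\label{Prop: FL descent}
Suppose that $K$ is a number field. If the comparison satisfies the fundamental lemma, so does its descendant.
\end{Prop}
\begin{proof}
Charts are compatible with base change, so it suffices to treat almost all places $w$ of $K$. Spread the chart out. With our measures,
\[
\Orb_b(\bfun_w)=\sum_\zeta\frac{\Delta(\zeta,b)}{\vol(\mathrm{Aut}\,\zeta)},
\]
where $\zeta$ runs over the isomorphism classes of $\calo_w$-points of $\calx$ above $\nu(b)$. If $b$ comes from $C'(\calo_w)$, then \eqref{eqn: Luna} identifies this sum with the one for $\caln$, since $P_2$ takes values in $T(\calo_w)$. The same applies to $X'$. So \eqref{eqn: FL} holds for $(N,N')$ at all regular points in the image of $C'(\calo_w)$.

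Now let $b\in\fc_{N'}(\calo_w)$ be any regular point, with reduction $\overline b$. Pull the \'etale map $C'\to\fc_{N'}$ back along the map $y\mapsto y^e\cdot\overline b$ from the affine line over the residue field. The result has a rational point above $y=0$. The component through this point is a geometrically irreducible curve, and it lies in a bounded family as $w$ and $\overline b$ vary. By Weil's bound, for almost all $w$ it has a rational point with $y\ne0$, whatever $\overline b$ is.

By Hensel's lemma, $y^e\cdot b$ then comes from $C'(\calo_w)$ for some $y\in\calo_w^\times$. Scaling by $y^e$ changes neither the unit functions nor, by the proof of Lemma \ref{Lem: homogeneous}, the transfer factors. So \eqref{eqn: FL} holds at $b$. At non-integral $b$ both sides vanish, because $\nu_1$ is finite. Restricting to $\{0\}\times B_1$ gives the result.
\end{proof}

\section{Matching and the Weil representation}\label{Section: Weil}

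\begin{Thm}\label{Thm: Weil}
Let $(V,V')$ be a linear pair over $k$ satisfying the fundamental lemma. Suppose that over the $p$-adic completion $F=k_v$ it satisfies \textup{(A2)} and has an elliptic point. If $f$ and $f'$ match over $F$, then so do $\omega(g)f$ and $\omega'(g)f'$ for every $g\in\Mp_2(F)$.
\end{Thm}

Write $\calv=[V/G]$. The hypotheses are unchanged when $k$ is replaced by a finite extension inside $F$.

\subsection{Parabolic descent}
After such an extension, we may assume that all central cocharacters over $B_F$ are defined over $k$, and that $\calv\times_\fc B$ has a $k$-point $(x_0,b)$. Passing to a pure inner form, assume $x_0\in V(k)$. The central cocharacters generate a split torus $A\subset M_{x_0}\subset G$. Define $A'\subset G'$ in the same way.

\begin{Lem}\label{Lem: Levi}
It suffices to prove Theorem \ref{Thm: Weil} when $A$ and $A'$ are central and act trivially.
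\end{Lem}
\begin{proof}
Let $L=Z_G(A)$. The fixed locus of $A$ in a regular orbit is a finite union of closed $L$-orbits, so $U_L=V_U^A\git L$ is finite \'etale over $U$. Each point of $V\times_\fc B$ determines a homomorphism $A\to G$. By rigidity of tori, these are all conjugate to the inclusion. For a given $b$, the points at which the homomorphism equals the inclusion form one $L$-orbit in $V^A$. This lifts $\nu$ to a finite \'etale map $B\to U_L$ with
\[
\calv\times_\fc B\cong[V^A_U/L]\times_{U_L}B.
\]

A generic cocharacter of $A$ defines a parabolic subgroup $Q=LR$ and a decomposition $V=V_-\oplus V^A\oplus V_+$. For $x\in V^A_U$, we have $M_x\subset L$, and $A$ acts trivially on the slice. Hence $r\mapsto rx$ is an isomorphism $R\to x+V_+$. Its Jacobian $J(x)$ is a semi-invariant unit on $V_U^A$. We weight $V^A$ by $\alpha$, the function $(P,J)$, and the quasi-character $\chi\otimes|\cdot|^{-1}$.

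On each pure inner form of $L$ over a completion, write the Haar measure of the corresponding form of $G$ as $dh\,dr\,dl$, with $dh$ a compactly supported measure. Put
\[
f_Q(x)=\iint f(h(x+z))\eta(h)\,dz\,dh,\qquad x\in V^A,\ z\in V_+.
\]
Then $\Orb(f_Q)=\Orb(f)$. The map $f\mapsto f_Q$ intertwines the Weil representations, because $V_+$ is isotropic with orthogonal complement $V^A\oplus V_+$. At almost all places it sends the unit function to the unit function, since $G/Q$ is proper. We make the same replacement for $V'$. The new linear pair satisfies the hypotheses of the theorem, and its conclusion implies the original one.
\end{proof}

We assume from now on that $A$ and $A'$ are central and act trivially. Replacing $k$ by a quadratic extension in which $v$ splits, we also obtain a second place $u\ne v$ with $k_u=F$ and the same local data.

\subsection{Isolating one endoscopic term}
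Let $b_u\in B(k_u)$ be elliptic and let $\Omega$ be a small compact open neighborhood of $b_u$. Let $f=\bigotimes_{w\ne u}f_w$ with $f_w=\bfun_w$ for almost all $w$. Put
\[
\Lambda_\Omega(f)=\sum_{b\in B(k)\cap\Omega}\ {\prod_{w\ne u}}^{\!*}\Orb_b(f_w).
\]
The star means that the factor at each finite $w$ is multiplied by $(1-\mathrm Nw^{-1})^{\dim A}$, and that the places are ordered by norm.

\begin{Prop}\label{Prop: unfolding}
For $\Omega$ small enough, the products converge, and the sum converges absolutely and depends continuously on the archimedean components of $f$. Let $\gamma\in\SL_2(k)\subset\Mp_2(\A)$, and write $\gamma=\gamma_u\gamma^u$. If $\gamma_u$ is close enough to $1$, then
\[
\Lambda_\Omega(\omega(\gamma^u)f)=\Lambda_\Omega(f).
\]
\end{Prop}
\begin{proof}
For $x\in\calv(k_w)$ regular, put $I_w(x)=\int f_w(gx)\chi(P(gx))\,dg$. Take $\Omega$ so small that $\nu$ is injective on it and $\nu(\Omega)$ lies in a Luna chart. We may then choose $f_u$, supported above $\nu(\Omega)$, such that
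\[
I_u(x)=|H^1(F,M_x)|^{-1}\exp(-2\pi i\inv\alpha(x,b))
\]
for $b\in\Omega$ and all $x$ above $\nu(b)$.

For $t\in H^1(k,G)$, transport $f_u\otimes f$ to a function $f_t$ on $V_t(\A)$. Rescale it to account for the difference between the local twists of $P$ and a twist defined over $k$. Let $A^+\subset A(k\otimes\rr)$ be the diagonally embedded group of positive real points, and put
\[
\Theta(f)=\sum_{t\in H^1(k,G)}\int_{G_t(\A)/G_t(k)A^+}\eta(g)\sum_{x\in V_t(k)}f_t(gx)\,dg.
\]
The inner sum is a theta series, so it is invariant under $\SL_2(k)$. Since $\gamma_u$ fixes $f_u$, it is enough to show that $\Theta$ converges absolutely and is a non-zero constant multiple of $\Lambda_\Omega$.

\emph{Unfolding.} Fix $a\in U(k)\cap\nu(\Omega)$, and write $a=\nu(b)$ with $b\in\Omega$. This $b$ is algebraic over $k$, but need not be rational. Let $\calv_a$ be the fiber of $\calv$ at $a$. It is a gerbe with connected reductive band $M$. Let $\widehat Z=Z(\widehat M)$, with its actions of the Galois groups $\Gamma\supset\Gamma_u$ of $k$ and $k_u$. By ellipticity, $A$ is the maximal split central torus of $M$ over both fields. Hence
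\begin{equation}\label{eqn: same component}
(\widehat Z^{\,\Gamma})^\circ=(\widehat Z^{\,\Gamma_u})^\circ.
\end{equation}
Also $X^*(M)^\Gamma=X^*(M)^{\Gamma_u}$, and the index of this lattice in $X^*(A)$ is independent of $a$. Up to a constant independent of $a$, the contribution of $a$ to $\Theta(f)$ is therefore
\[
\sum_{x\in\calv_a(k)}\tau(M_x){\prod_w}^* I_w(x),
\]
where $\tau$ is the Tamagawa number.

Suppose that $\calv_a$ has a $k$-point $x_0$, and let $M=M_{x_0}$. We recall three facts from \cite{Kot86,Kot88}. The image of $H^1(k,M)$ in $\bigoplus_wH^1(k_w,M)$ is the annihilator of $\pi_0(\widehat Z^\Gamma)$. The non-empty fibers of this map have $|\ker^1(k,\widehat Z)|$ elements. Every inner form of $M$ has Tamagawa number $|\pi_0(\widehat Z^\Gamma)|/|\ker^1(k,\widehat Z)|$. So the contribution of $a$ equals
\begin{equation}\label{eqn: prestabilization}
\sum_{\kappa\in\pi_0(\widehat Z^\Gamma)}{\prod_w}^*\sum_{x\in\calv_a(k_w)}\la\kappa,\inv(x_0,x)\ra I_w(x).
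\end{equation}
The class $\alpha(\cdot,b)-\alpha(x_0,b)$ is that of the central extension of $M$ by $\mu_e$ defined by $\kappa(b)$. With the appropriate sign convention for the pairing, its local value at $x$ is $\la\kappa(b),\inv(x_0,x)\ra$.

The pairing at $u$ is perfect. So the factor at $u$ vanishes unless $\kappa$ and $\kappa(b)$ agree in $\pi_0(\widehat Z^{\Gamma_u})$. By \eqref{eqn: same component}, this happens for at most one $\kappa$, and it happens exactly when $\kappa(b)$ is fixed by $\Gamma$. By Definition \ref{Def: weighted}(3), that is equivalent to $b\in B(k)$. In this case, the reciprocity law for $\alpha(x_0,b)$ shows that \eqref{eqn: prestabilization} is the term of $\Lambda_\Omega(f)$ indexed by $b$, up to the convergence factor at $u$.

Suppose next that $b\in B(k)$ and $\calv_a(k)$ is empty. By \eqref{eqn: same component}, the map $H^1(k,X^*(M))\to H^1(k_u,X^*(M))$ is injective. By Poitou--Tate duality, $\ker^2(k,M/M_{\mathrm{der}})=0$. Under this condition, gerbes with band $M$ satisfy the Hasse principle \cite[Section 6]{Borovoi}. So some $\calv_a(k_w)$ is empty, and the term indexed by $b$ vanishes too.

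\emph{Convergence.} Replace $f_w$ and $\chi$ by their absolute values, and put $J_w(a)=\sum_xI_w(x)$. By \eqref{eqn: prestabilization}, the contribution of $a$ is $O(\prod^*J_w(a))$. Only points $a$ with bounded denominators occur. Let $\|a\|\ge1$ be their archimedean size. Choose an invariant polynomial $h$ that vanishes outside $U$ and nowhere on $\nu(\Omega)$.

The number $J_w(a)$ is an integral over the points of affine varieties of bounded degree. The measure comes from a relative top form whose square is regular where $h\neq0$, and $P$ is a unit there. Hence
\[
J_w(a)\le c\,\max(1,|h(a)|_w^{-1})^{d},
\]
with $c$ and $d$ independent of $w$ and $a$. The archimedean places contribute a further factor $\|a\|^{-l}$, for any $l$, times a Schwartz seminorm. We use these bounds at the places dividing $h(a)$ and at a fixed finite set of places.

At the other places, Lang's theorem gives $J_w(a)=\vol(M(\calo_w))^{-1}$. Up to a bounded factor, the starred product of these numbers converges to a partial Artin $L$-value $L(1,\varrho_a)$. Here $\varrho_a$ is the non-trivial part of the rational representation $X^*(M)\otimes\mathbb Q$. Its image has bounded order and its conductor is polynomially bounded in $\|a\|$. By Artin induction and the class number formula, so is the $L$-value. Thus the contribution of $a$ decays faster than any power of $\|a\|$.
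\end{proof}

The proposition applies equally to $V'$, giving functionals $\Lambda'_\Omega$.

\subsection{Moving to the unramified places}
\begin{Lem}\label{Lem: approximation}
Let $S$ be a finite set of places containing the archimedean ones. The elements $\gamma\in\SL_2(k)$ whose bottom row $(c,d)$ satisfies $\min(w(c),w(d))\in e\zz$ for all $w\notin S$ are dense in $\SL_2(k_S)$.
\end{Lem}
\begin{proof}
Fix a small open box in $k_S^2$ for the bottom row. Let $m$ be a large positive integer close to $1$ at the finite places of $S$. Multiplication by $m^e$ preserves the finite part of the box and dilates the archimedean part. Pairs of $S$-integers that are coprime outside $S$ have positive density in every congruence class at $S$, so the dilated box contains such a pair. Divide it by $m^e$. The possible top rows form an affine line, on which we use weak approximation.
\end{proof}

Let $b,\tilde b\in B(k)$ be close to $b_u$ at $u$. Let $S\ni u$ be a finite set of places, containing the archimedean ones, outside which \eqref{eqn: FL} holds and all the data, including $b$ and $\tilde b$, have good reduction. Put $S_0=S\smallsetminus\{u\}$. Let $(f,f')$ and $(\tilde f,\tilde f')$ be tensor products over $S_0$ of matching functions. In the next statement, $\Orb_b$ denotes the product of the orbital integrals over $S_0$.

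\begin{Prop}\label{Prop: determinant}
For every $g\in\prod_{w\in S_0}\Mp_2(k_w)$,
\[
\Orb_b(\omega(g)f)\,\Orb'_{\tilde b}(\omega'(g)\tilde f')=\Orb'_b(\omega'(g)f')\,\Orb_{\tilde b}(\omega(g)\tilde f).
\]
\end{Prop}
\begin{proof}
The starred products of $\Orb_b(\bfun_w)$ and of $\Orb'_b(\bfun'_w)$ over $w\notin S$ converge to non-zero numbers. Their ratio is
\[
c^S=\prod_{w\notin S}c_w(1-\mathrm Nw^{-1})^{\dim A-\dim A'},
\]
and the same holds for $\tilde b$.

Fix small neighborhoods $\Omega$ and $\widetilde\Omega$ of $b$ and $\tilde b$ at $u$. By Lemma \ref{Lem: approximation}, choose $\gamma_j\in\SL_2(k)$ whose components, suitably lifted, tend to $1$ at $u$ and to $g^{-1}$ on $S_0$. Write $g_j^{-1}$ for the component on $S_0$. For $w\notin S$ we have $\gamma_{j,w}\in\mathbf n(\tau)\mathbf m(y)\SL_2(\calo_w)$ with $y$ an $e$-th power. By Lemma \ref{Lem: homogeneous} and the fundamental lemma,
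\[
\Orb(\omega(\gamma_{j,w})\bfun_w)=\epsilon_{j,w}\,c_w\Orb'(\omega'(\gamma_{j,w})\bfun'_w)
\]
on all of $B(k_w)$. The constants $\epsilon_{j,w}$ are non-zero, and for fixed $j$ almost all equal $1$. Put $\epsilon_j=c^S\prod_w\epsilon_{j,w}$. For large $j$, two applications of Proposition \ref{Prop: unfolding} give
\begin{align*}
\Lambda_\Omega(\omega(g_j)f\otimes\bfun^S)&=\Lambda_\Omega(f\otimes\omega(\gamma_j^S)\bfun^S)\\
&=\epsilon_j\Lambda'_\Omega(f'\otimes\omega'(\gamma_j^S)\bfun'^S)=\epsilon_j\Lambda'_\Omega(\omega'(g_j)f'\otimes\bfun'^S).
\end{align*}
The same identity holds for $(\widetilde\Omega,\tilde f,\tilde f')$ with the same $\epsilon_j$. Cross-multiply to eliminate $\epsilon_j$, and let $j\to\infty$. By continuity, we may replace $g_j$ with $g$.

Now shrink $\Omega$ to $b$ and $\widetilde\Omega$ to $\tilde b$. By absolute convergence, each sum tends to a single term. The factors outside $S$ cancel by the first paragraph.
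\end{proof}

\subsection{Proof of Theorem \ref{Thm: Weil}}
We need a supply of auxiliary functions. Let $w$ be any place and $b\in B(k_w)^+$. Suppose that every $k_w$-point of $\nu^{-1}(\nu(b))$ is the image of a point of $\calv'(k_w)$. Take $f_w$ supported near one point above $\nu(b)$, with $\Orb_b(f_w)\ne0$. Then $\Orb(f_w)$ is smooth and compactly supported near $\nu^{-1}(\nu(b))$. As $\pi'$ is a submersion over $B$, the function $f_w$ has a transfer. We say that the resulting matching functions \emph{detect} $b$.

Fix matching functions $(\tilde f,\tilde f')$ over $F$ that detect some $\tilde b_v\in B(F)^+$. Let $g$ lie in the open subgroup of $\Mp_2(F)$ that fixes both. We claim that
\begin{equation}\label{eqn: claim}
\Orb_{b_v}(\omega(g)f)=\Orb'_{b_v}(\omega'(g)f')
\end{equation}
for all matching $(f,f')$ and all $b_v\in B(F)$.

By a theorem of Moret-Bailly \cite{MB}, a smooth geometrically irreducible variety has a point in prescribed non-empty open sets at finitely many places, over a finite extension in which those places split completely. Apply this to $B\times B$. We obtain an extension of $k$, split at $u$ and $v$, and rational points $b,\tilde b$ of $B$ over it. They are close to $b_v$ and $\tilde b_v$ at all places above $v$, and both are close to $b_u$ at all places above $u$.

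The gerbes of $\calv$ and $\calv'$ at the finitely many closed points above $\nu(b)$ and $\nu(\tilde b)$ have points at almost all places. Make a further extension, again split above $u$ and $v$, whose completions at the remaining exceptional places are large. Then $b$ and $\tilde b$ can be detected at every place not above $v$; above $u$ this uses (A2). The point $\tilde b$ is detected above $v$ by $(\tilde f,\tilde f')$. We apply Proposition \ref{Prop: determinant} over this field, with one place above $u$ in the role of $u$. Away from $v$ we use detecting functions and the identity of $\Mp_2$.

If $b_v\in B(F)^+$, use $(f,f')$ and $g$ at one place above $v$, and detecting functions and the identity at the others. All the other factors cancel, and \eqref{eqn: claim} follows by local constancy.

If $b_v\notin B(F)^+$, use $(f,f')$ and $g$ at every place above $v$. The left side of Proposition \ref{Prop: determinant} vanishes. The right side is a non-zero multiple of a power of $\Orb'_{b_v}(\omega'(g)f')$. So both sides of \eqref{eqn: claim} vanish.

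Thus matching is preserved by an open subgroup of $\Mp_2(F)$. It is also preserved by all $\mathbf n(\tau)$. Together these generate $\Mp_2(F)$, since they generate $\SL_2(F)$ and the cover does not split.\qed

\section{Square-integrable orbital integrals}\label{Section: depth}

This section is local. Let $V\ne0$ be a generically free orthogonal representation of $G$ over a $p$-adic field $F$, satisfying \eqref{eqn: tempered}. Let $\eta$ be a unitary character of $G(F)$, and put $\cals=\cals(V(F))$. Let $\calh$ be the Hilbert space of functions $\phi$ on $V(F)$ with $\phi(gx)=\eta(g)^{-1}\phi(x)$ that are square-integrable modulo $G(F)$. Define
\[
\Av f(x)=\int_{G(F)}f(gx)\eta(g)\,dg.
\]

Let $\varpi$ be a uniformizer. At $\lambda(\varpi)$, the matrix coefficients of $\cals$ are $O(|\varpi|^{\rho_V(\lambda)/2})$, while the Cartan double coset has volume $O(|\varpi|^{-\rho_\fg(\lambda)/2})$. So the matrix coefficients are integrable (compare \cite{KP26}). Hence $\Av\cals\subset\calh$, and
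\begin{equation}\label{eqn: Plancherel}
\la\Av f_1,\Av f_2\ra_\calh=\int_{G(F)}\la f_1(g\,\cdot),f_2\ra_{L^2(V(F))}\,\eta(g)\,dg.
\end{equation}
Functions with regular support show that $\Av\cals$ is dense.

Fix $y\in F^\times$ with $|y|\ne1$, and put $\sigma\phi(x)=|y|^{\dim V/2}\phi(yx)$. This operator is unitary on $\calh$ and commutes with $\Av$. Since $y^\zz$ acts properly on $\fc(F)\smallsetminus\{0\}$, we have $\sigma^j\to0$ weakly as $|j|\to\infty$.

\begin{Prop}\label{Prop: saturation}
Let $\phi\in\calh$ and $c\in\cc$ with $|c|=1$. If $\sigma\phi-c\phi\in\Av\cals$, then $\phi\in\Av\cals$.
\end{Prop}

Averaging over the finite group $G(F)/G^\circ(F)$ reduces this to connected $G$, which we now assume.

\subsection{Tiles}
Let $(\ ,\ )$ be the bilinear form on $V$. Give $W=V(F)^2$ the symplectic form $[(x,\xi),(x',\xi')]=(x,\xi')-(\xi,x')$ and the self-dual measure. The operators
\[
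h(x,\xi)f(z)=\psi\big((\xi,z)+\tfrac12(\xi,x)\big)f(z+x)
\]
satisfy $h(w)h(w')=\psi(\frac12[w,w'])h(w+w')$. Call a lattice $L\subset W$ \emph{wide} if $\psi(\frac12[\ ,\ ])$ is trivial on the dual lattice $L^\perp$. A \emph{tile} is a coset $Y=w+L$ of a wide lattice. It defines an orthogonal projection
\[
\Pi_Y=\vol(L^\perp)^{-1}\int_{L^\perp}\psi([w,z])h(z)\,dz
\]
onto a finite-dimensional subspace $\cals_Y\subset\cals$. Every test function lies in $\cals_L$ for $L$ large. We have $g\cals_Y=\cals_{gY}$ for $g\in G(F)$, and $\sigma\cals_Y=\cals_{sY}$, where $s(x,\xi)=(y^{-1}x,y\xi)$.

The Plancherel formula for the Heisenberg group gives $\tr(\Pi_Y\Pi_{Y'})=\vol(Y\cap Y')$. So disjoint tiles give orthogonal subspaces. If $Y$ is covered by finitely many disjoint tiles $Y_i$, then $\tr(\Pi_Y\sum_i\Pi_{Y_i})=\tr\Pi_Y$, and therefore
\begin{equation}\label{eqn: cover}
\cals_Y\subset\bigoplus_i\cals_{Y_i}.
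\end{equation}

\subsection{Depth}
Let $\calb$ be the extended Bruhat--Tits building of $G$. It is a complete CAT(0) space on which $G(F)$ acts cocompactly. By \cite{Landvogt} it maps to the space of norms on $V(F)$, equivariantly and affinely on apartments. We obtain norms $|\cdot|_p$, for $p\in\calb$, such that $\log|x|_p$ is convex and uniformly Lipschitz in $p$. For $w=(x,\xi)$ and $\tau\in\rr$, put
\[
\|w\|_{p,\tau}=\max\big(|y|^{-\tau}|x|_p,\,|y|^{\tau}|\xi|_p\big),\qquad \|w\|_p=\|w\|_{p,0},\qquad d(w)=\inf_{p\in\calb}\|w\|_p.
\]
The logarithm of $\|w\|_{p,\tau}$ is convex on $\calb\times\rr$, and $\|s^jw\|_p=\|w\|_{p,j}$. The \emph{depth} $d$ is $G(F)$-invariant.

If $d(w)>0$, the infimum is attained. To see this, write a minimizing sequence as $g_jp_j$ with $p_j\to p$. A subsequence of $g_j^{-1}w$ converges to a vector of norm $d(w)$ at $p$. By the ultrametric inequality, $\|w\|_{g_jp}=d(w)$ for large $j$ in this subsequence.

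Fix $r>0$ so large that the lattice $\{z:\|z\|_p<r\}$ is wide for every $p$. This is possible by cocompactness.

\begin{Lem}\label{Lem: tiling}
There is a partition of $W$ into tiles $Y$, each of one of two kinds.
\begin{enumerate}
\item Shallow tiles, on which $d\le r$.
\item Deep tiles, for which $d>r$ on $s^jY$, either for all $j\ge0$ or for all $j\le0$.
\end{enumerate}
\end{Lem}
\begin{proof}
Fix $p_0\in\calb$ and put $r(w)=\max(r,d(w))$. The set $\{p:\|w\|_p\le r(w)\}$ is non-empty, closed and convex. Let $p(w)$ be its point nearest to $p_0$, and put
\[
Y(w)=w+\{z:\|z\|_{p(w)}<r(w)\}.
\]
Let $w'\in Y(w)$. By continuity and the ultrametric inequality,
\begin{equation}\label{eqn: local agreement}
\max(r(w),\|w'\|_{p,\tau})=\max(r(w),\|w\|_{p,\tau})\quad\text{for $(p,\tau)$ near $(p(w),0)$.}
\end{equation}
A local minimum of a convex function is a global minimum. If $d(w)\le r$, then clearly $d(w')\le r$. If $d(w)>r$, then $\|w'\|_p=\|w\|_p$ near $p(w)$, so $d(w')=d(w)$. In both cases $r(w')=r(w)$. By \eqref{eqn: local agreement}, the convex sets attached to $w$ and $w'$ agree near $p(w)$, so $p(w')=p(w)$. Hence $Y(w')=Y(w)$, and the tiles $Y(w)$ partition $W$.

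Suppose that $d(w)>r$. Then $\|w\|_{p,\tau}\ge d(w)$ on at least one of the half-spaces $\tau\ge0$ and $\tau\le0$. Otherwise a geodesic joining two points with smaller values would cross $\tau=0$, contradicting the definition of $d(w)$. For $w'\in Y(w)$, the functions $\|w'\|_{p,\tau}$ and $\|w\|_{p,\tau}$ agree near $(p(w),0)$ in this half-space. So $(p(w),0)$ also minimizes $\|w'\|_{p,\tau}$ on the half-space, and $Y(w)$ is deep.
\end{proof}

\subsection{Proof of Proposition \ref{Prop: saturation}}
Let $\cals_{\le r}$ and $\cals_{>r}$ be the sums of the spaces $\cals_Y$ over the shallow and the deep tiles. Tiles are compact and open, so \eqref{eqn: cover} gives $\cals=\cals_{\le r}\oplus\cals_{>r}$. It also shows that $\cals_Y\subset\cals_{\le r}$ for \emph{every} tile on which $d\le r$, and similarly for $d>r$. In particular, both summands are stable under $G(F)$.

By \eqref{eqn: Plancherel}, the spaces $\Av\cals_{\le r}$ and $\Av\cals_{>r}$ are orthogonal. A shallow tile lies in a ball $\{z:\|z\|_p\le r\}$, so some translate of it lies in a fixed lattice. Hence $\Av\cals_{\le r}$ is finite-dimensional. Since $\Av\cals$ is dense, it follows that
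\[
\Av\cals_{\le r}=(\Av\cals_{>r})^\perp.
\]

Take $r$ so large that $\sigma\phi-c\phi$ and $\sigma^{-1}\phi-c^{-1}\phi$ lie in $\Av\cals_{\le r}$. Let $Y$ be a deep tile and $f\in\cals_Y$. Suppose that $\sigma^jf\in\cals_{>r}$ for all $j\ge0$; the other case is symmetric. Then
\[
\la\phi,\sigma^{j+1}\Av f\ra=\la\sigma^{-1}\phi,\sigma^j\Av f\ra=c^{-1}\la\phi,\sigma^j\Av f\ra\qquad(j\ge0).
\]
These numbers have constant absolute value and tend to $0$. So $\phi$ is orthogonal to $\Av f$. Thus $\phi\in(\Av\cals_{>r})^\perp=\Av\cals_{\le r}$.\qed

\section{Proof of Theorem \ref{Thm: main}}\label{Section: proof}

Say that \emph{transfer holds at} $b_0\in\fc'(F)$ if every $\Orb(f)$ agrees with some $\Orb'(f')$ near $b_0$. The function $\Orb(f)$ vanishes outside a compact subset of $\fc'(F)$, and we may multiply $f'$ by locally constant functions on $\fc'(F)$. So it suffices to prove that transfer holds at every point.

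In case (a) we prove a second statement at the same time. Here $\nu$ is birational by Definition \ref{Def: weighted}(3), so it is an isomorphism, as $\fc$ is normal. Above a neighborhood of $b_0$, a Luna chart gives smooth positive invariant measures on the spaces $X_t(F)$. Take their quotients by Haar measure and multiply by $|\chi\circ P|^{-2}$. This defines a measure $m$ on $U(F)$ near $b_0$. By Lemma \ref{Lem: bounded}, it is independent of all choices up to factors bounded above and below. Define $m'$ similarly. The second statement is that $m\asymp m'$ near $b_0$.

We argue by induction on the codimension of the Luna stratum containing $\nu(b_0)$. In codimension zero, both statements follow from (A2). There is nothing to prove unless $b_0$ lies in the closure of $B(F)^+$. In that case, (A2) and Lemma \ref{Lem: bounded} provide semi-simple $F$-points $x$ and $x'$ above $\nu(b_0)$ and $b_0$. Choose a linear chart over $F$. By Lemma \ref{Lem: germs}, our statements at $b_0$ are equivalent to those at the origin for the descendant.

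\subsection{Reduction to algebraic points}
The linear model $(N,N')$ is invariant under translation by $Z$. So we may replace $b_0$ by the point with coordinates $(z,0)$, for any small $z\in Z(F)$. These points form a neighborhood of $b_0$ in the reduced subvariety of $\fc'$ lying above the strata of the given codimension. This subvariety is defined over $k$ and smooth at $b_0$, so its algebraic points are dense there.

We may therefore assume that $b_0$, $x$ and $x'$ are defined over a number field inside $F$. By (A1), we may choose a new linear chart over that field. By Section \ref{Section: descent}, its descendant $(V,V')$ satisfies all the hypotheses of Theorem \ref{Thm: Weil}.

\subsection{The obstruction to transfer}
Let $b_1\in\fc_{V'}(F)$ be non-zero. After scaling by an $e$-th power, it lies in the chart. Since $\nu_1(b_1)\ne0$ and $V^{G_x}=0$, it lies above a stratum of smaller codimension. By induction and Lemma \ref{Lem: homogeneous}, our statements hold for the descendant at $b_1$.

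Let $\calt\subset\cals(V,F)$ be the space of functions that have a transfer. We have just shown that $\calt$ contains every function vanishing on the null cone. In particular it contains $\omega(\mathbf n(\tau))f-f$ for all $f$ and $\tau$. By Theorem \ref{Thm: Weil}, $\calt$ is stable under $\Mp_2(F)$. This group is generated by the conjugates of the $\mathbf n(\tau)$, so
\begin{equation}\label{eqn: trivial action}
\Mp_2(F)\text{ acts trivially on }\cals(V,F)/\calt.
\end{equation}
It remains to prove that this quotient vanishes.

\subsection{Case (b)}
The space $\calt$ contains all functions with zero orbital integrals. So a non-zero linear form on $\cals(V,F)/\calt$ restricts to an exceptional distribution on some $V_t(F)$. Each $V_t$ is the non-trivial part of the slice at a point of $\calx(F)$, so there is no such form.

\subsection{Case (a)}
Define $m$ and $m'$ on all of $U_1(F)$, using Haar measures on the spaces $V_t(F)$ and $V'_t(F)$. Since $\Orb_{\pi(x)}(f)=\Delta(x,\pi(x))\Av f(x)$, multiplication by the transfer factor identifies the sum of the Hilbert spaces $\calh$ of the forms $V_t$ with $L^2(m)$. The same holds for $V'$ and $L^2(m')$.

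Fix an $e$-th power $y$ with $|y|\ne1$. By Lemma \ref{Lem: homogeneous}, $\mathbf m(y)$ acts on the two spaces of orbital integrals by $\varphi\mapsto\xi(y)\varphi(y\,\cdot)$ and $\varphi\mapsto\xi'(y)\varphi(y\,\cdot)$. Theorem \ref{Thm: Weil} gives $\xi(y)=\xi'(y)$. This operator is unitary for both $m$ and $m'$, so $dm/dm'$ is invariant under $y$. It is bounded above and below near every non-zero point of $\fc_V(F)$, and $y^\zz$ acts cocompactly on the set of such points. Hence $m\asymp m'$, which is the second statement.

Now let $f\in\cals(V,F)$. Then $\Orb(f)\in L^2(m)=L^2(m')$, so it corresponds to a family of square-integrable equivariant functions $\phi_t$ on the spaces $V'_t(F)$. By \eqref{eqn: trivial action}, $\omega(\mathbf m(y))f-f$ has a transfer. This says that $\pm\sigma\phi_t-\phi_t$ is the average of a test function. By Proposition \ref{Prop: saturation}, so is $\phi_t$. Hence $f\in\calt$.\qed

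\section{Applications}\label{Section: applications}

\subsection{Double coset spaces and their twists}
Let $H_1,H_2$ be reductive subgroups of a connected reductive group $G_0$. Let $X=G_0$, and let $G$ be the quotient of $H_1\times H_2$ by $Z(G_0)\cap H_1\cap H_2$. At a semi-simple point $x$, the representations of $H_x=H_1\cap xH_2x^{-1}$ satisfy
\[
N_x\oplus\fh_1\oplus\mathrm{Ad}(x)\fh_2\cong\fg_0\oplus\fh_x.
\]
Over $\overline k$, a representation is orthogonal exactly when it is self-dual and its symplectic constituents have even multiplicity. The four Lie algebras are orthogonal, so $N_x$ is too. The same isomorphism shows that \eqref{eqn: tempered} follows from the usual condition that $\rho_{\fg_0}(\lambda)>2\rho_{\fh_i}(\lambda)$ for all cocharacters of $H_i$ not central in $G_0$.

\begin{Prop}\label{Prop: twists}
If $X$ is orthogonal, $X'$ is a twist of $X$, and $\nu$ is the identity, then \textup{(A1)} holds.
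\end{Prop}
\begin{proof}
The points $x$ and $x'$ are geometrically isomorphic $K$-points of $[X/\widetilde G]$. So $(X',x')$ is obtained from $(X,x)$ by twisting with a class in $H^1(K,\widetilde G_x)$.

A fiber of $\pi$ has only one closed $G$-orbit, so $\widetilde G=G\widetilde G_x$. Let $\Sigma\to N$ be a Luna chart for $\widetilde G$ at $x$. Then $G\times^{G_x}\Sigma=\widetilde G\times^{\widetilde G_x}\Sigma=X\times_\fc C$. Taking quotients by $G$ gives $\Sigma\git G_x=C$. Hence $N\git G_x=N\git\widetilde G_x$, first near the origin and then everywhere by scaling. So $\Sigma$ is also a Luna chart for $G$, and $G_x$-invariant linear and quadratic forms on $N$ are $\widetilde G_x$-invariant. Twisting gives a Luna chart at $x'$ with $\nu_1=\mathrm{id}$ and $q'=q$.
\end{proof}

For generically free actions, (A2) and (A3) are trivial. So Theorem \ref{Thm: twists} follows by applying Theorem \ref{Thm: main}(a) in both directions.

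For the Jacquet--Rallis comparison, take $G=\GL_n$ acting on $X=\{s\in\Res_{E/k}\GL_{n+1}:s\overline s=1\}$. Transposition preserves all invariants, and twisting by it gives $\U(n)$ acting on $\U(n+1)$. The latter stack is the double coset stack of the strongly tempered subgroup $\U(n)\subset\U(n)\times\U(n+1)$. The transfer factor of \cite{Zh14} is a unitary Hecke character of $E$ evaluated on a semi-invariant. Thus \cite{Yun} and Theorem \ref{Thm: twists} give transfer in both directions.

\subsection{Symmetric spaces}
Let $X=G_0/H$ with $H=G_0^\theta$, viewed as an $H$-variety and embedded in $G_0$ by symmetrization. Over $\overline k$ we have $X\git H=A/W$, where $A$ is now a maximal $\theta$-split torus and $W$ is the little Weyl group \cite{Richardson}.

\begin{Prop}\label{Prop: symmetric}
Let $X$ and $X'$ be symmetric spaces. Suppose that over $\overline k$ the map $\nu$ is induced by an isomorphism $A'\cong A$ under which $W'\subset W$. Then \textup{(A1)} holds.
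\end{Prop}
\begin{proof}
Over $\overline K$, choose the tori and the isomorphism so that $x'\in A'$ maps to $x\in A$. Any two choices are conjugate under $H_x\times H'_{x'}$. The slices $N$ and $N'$ are infinitesimal symmetric spaces with Cartan subspace $\fa=\mathrm{Lie}\,A$. Their quotients are $\fa/W_x$ and $\fa/W'_x$.

Choose a faithful representation of $G_0\rtimes\la\theta\ra$ and an equivariant projection $\mathrm{pr}$ of its endomorphisms onto $\fg_0$. The map $\ell(xz)=\frac12\mathrm{pr}(z-z^{-1})$, for $z$ in the symmetric space of the centralizer of $x$, is a Luna chart over $K$. It sends $A$ to $\fa$. Define $\ell'$ similarly.

On henselizations, $\ell|_A\circ(\ell'|_A)^{-1}$ is a $W'_x$-equivariant automorphism of $\fa$ tangent to the identity. It is a combination of equivariant polynomial maps $\fa\to\fa$ with invariant coefficients. These polynomial maps extend equivariantly to $N'$. For the identity component of $H'_{x'}$, this holds because they are generated by gradients of invariants \cite{Solomon}; we then average over the components. Compose $\ell'$ with the resulting extension. We obtain a Luna chart at $x'$ that agrees with $\ell$ on $A$. This property determines the chart, so it is defined over $K$.

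In these charts $\nu$ is the natural map $\fa/W'_x\to\fa/W_x$. It is homogeneous and splits off $Z=\fa^{W_x}$. Let $q$ be an invariant non-degenerate form on $V$. The gradient of $q\circ\nu_1$, with respect to any invariant non-degenerate form on $V'$, is an equivariant linear map that is bijective on the Cartan subspace. So it has dense image, and $q\circ\nu_1$ is non-degenerate.
\end{proof}

The next criterion is a variant of those in \cite{JR,AG,Aizenbud}. Let $(H,V)$ be an infinitesimal symmetric space. A nilpotent $x\in V$ is \emph{distinguished} if every element of $V$ commuting with it is nilpotent. Let $h\in\fh$ be the semi-simple member of a normal $\mathfrak{sl}_2$-triple through $x$.

\begin{Lem}\label{Lem: criterion}
If $\tr(\ad h|\fh_x)\ne\dim V$ for every distinguished nilpotent $x$, then $V$ carries no exceptional distribution.
\end{Lem}
\begin{proof}
There are finitely many nilpotent orbits, so some orbit $H(F)x$ is open in the support of an exceptional distribution. On it, the distribution is a non-zero equivariant measure. The conormal directions at $x$ therefore lie in the wave front set. They are nilpotent, since the Fourier transform is supported on the null cone. So $x$ is distinguished.

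Scaling $x$ by $t^2$ is the action of the cocharacter with derivative $h$. As $\eta$ is unitary, $f\mapsto f(t^2\,\cdot)$ multiplies the measure by a scalar of absolute value $|t|^{-\tr(\ad h|\fh_x)}$. Invariance under $\mathbf m(t^2)$ forces $\tr(\ad h|\fh_x)=\dim V$.
\end{proof}

\subsection{Unitary Friedberg--Jacquet periods}
We prove Theorem \ref{Thm: applications}(1). Realize $E/F$ as a completion of a quadratic extension of $k$, with quadratic character $\varepsilon$. Let
\[
X=\calq_n=\U(W_1\oplus W_2)/\U(W_1)\times\U(W_2),\qquad G=\U(W_1)\times\U(W_2),
\]
with $\dim W_i=n$. By \cite{Les22}, the quotient map sends $x$ to the characteristic polynomial of a Hermitian operator $R(x)$ on $W_1$. For regular $x$, the stabilizer is the centralizer of $R(x)$ in $\U(W_1)$.

Fix $n=n_1+n_2$ and Hermitian spaces $V_i$ of dimension $n_i$ and maximal Witt index. Take
\[
X'=\calq_{n_1}\times\calq_{n_2},\qquad G'=\prod_{i=1}^2\SU(V_i)\times\U(V_i).
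\]
This group has the same geometric orbits as the product of the full unitary groups, and its generic stabilizers are tori. Since $H^1(F,\SU(V_i))=1$, only the second Hermitian form in each factor varies among the pure inner forms. These are therefore exactly the endoscopic symmetric spaces of \cite{Les22}. The map $\nu$ sends a pair of monic polynomials $b=(p_1,p_2)$ to $p_1p_2$.

Let $\mathsf D(b)$ be the resultant of $p_1$ and $p_2$. The transfer factor of \cite[Appendix A]{Les22}, which we also use for ramified $E/F$, is
\[
\varepsilon(\mathsf D(b))\,|\mathsf D(b)|\cdot\varepsilon\big(\mathrm{disc}\ker p_2(R(x))/\mathrm{disc}\,V_2\big).
\]
We move the first two factors to $X'$, by taking $P'=\mathsf D^{-1}$ and $\chi'=\varepsilon|\cdot|$. The last factor comes from a class $\alpha$ with $e=2$. Indeed, the Hermitian line $\det\ker p_2(R(x))\otimes\det V_2^{-1}$ is a $\U(1)$-torsor, and $\alpha$ is its boundary under the squaring map of $\U(1)$. The element $\kappa(b)$ records which eigenvalues of $R(x)$ are roots of $p_2$, so it determines $b$ in its fiber. We have thus defined a comparison. Matching for it is matching in the sense of \cite{Les22}, for all the pure inner forms at once.

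\emph{Admissibility.} Condition (A1) follows from Proposition \ref{Prop: symmetric}. By the proof of Proposition \ref{Prop: twists}, charts for the full unitary groups are also charts for $G'$.

For (A2), the form $\mathrm{Tr}(z\overline{z'}/p_i'(t))$ on $E[t]/(p_i)$ has maximal Witt index, so a multiple of it is isometric to $V_i$. This gives a Hermitian operator on $V_i$ with characteristic polynomial $p_i$. It equals $R(x)$ for a suitable second Hermitian form.

For (A3), factor the two polynomials of $b_0$ into powers $s^m$ of distinct irreducibles. Perturb each power to an irreducible polynomial. The factor of the stabilizer attached to it has a split part only if $E$ embeds in $F[t]/(s)$, and this part then has rank one. By Hensel's lemma, both the factorization and the embedding persist over an \'etale neighborhood of $b_0$. So the cocharacters extend.

\emph{The fundamental lemma.} At almost all inert places this is the main theorem of \cite{Les22}. At split places it is parabolic descent. There the orbital integral counts lattices stable under two involutions. Fix the intersection of such a lattice with the subspace belonging to $p_1$, and its image in the quotient. The lattices with these two pieces form a torsor under the kernel, modulo integral points, of an integral linear map whose determinant is $\mathsf D(b)$ up to a unit. So there are $|\mathsf D(b)|^{-1}$ of them, as required.

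\emph{Exceptional distributions.} By the list of descendants in \cite{Les22}, the non-trivial part of a slice is geometrically a product of adjoint representations $\mathfrak{sl}_m$ and of tangent spaces of $\GL_{2m}/\GL_m\times\GL_m$. Every nilpotent element of such a factor satisfies $\tr(\ad h|\fh_x)<\dim V$. For $\mathfrak{sl}_m$ the trace is the dimension of the orbit, and for the other factors this is \cite[Lemma 3.1]{JR}. Lemma \ref{Lem: criterion} and Theorem \ref{Thm: main}(b) finish the proof.\qed

\subsection{Symplectic periods}
We prove Theorem \ref{Thm: applications}(2). Globalize $D$, and take trivial transfer factors. The two spaces are twists of each other by the connected group $\Sp_{2n}\rtimes\mathrm{PGSp}_{2n}$. They are isomorphic over $\calo_w$ for almost all $w$, so the fundamental lemma is trivial. Proposition \ref{Prop: twists} gives (A1). The generic stabilizers are forms of $\SL_2^n$, so (A3) is vacuous. Condition (A2) holds for either space, since a gerbe with connected semi-simple band over a $p$-adic field has a point \cite[Sections 5--6]{Borovoi}.

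Geometrically, the non-trivial part of a slice is a product of tangent spaces of $\SL_{2m}/\Sp_{2m}$, with $m\ge2$. A distinguished nilpotent $x$ in such a factor has Jordan type $(m,m)$, since otherwise it commutes with a non-trivial self-adjoint projection. Then $\fh_x=\mathfrak{sl}_2[x]/(x^m)$, and
\[
\tr(\ad h|\fh_x)=3m(m-1)>(2m+1)(m-1)=\dim V.
\]
So Theorem \ref{Thm: main}(b) applies in both directions.\qed

\subsection{A counterexample}\label{Section: counterexample}
Let $\SL_2$ act on $X=M_2$ by left multiplication. Let $\SL_1(D)$ act on $X'=D$, for a quaternion division algebra $D$ over $k$. These are generically free orthogonal varieties. They are twists of each other, with quotient maps the determinant and the reduced norm. With trivial transfer factors they form an admissible comparison, and the fundamental lemma holds wherever $D$ splits. At the origin, \eqref{eqn: tempered} holds with equality.

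Let $F$ be a $p$-adic completion at which $D$ ramifies. For integral $a\ne0$, the orbital integral of the characteristic function of $M_2(\calo_F)$ at $a$ counts the sublattices of $\calo_F^2$ of index $|a|^{-1}$. It is unbounded as $a\to0$. Every orbital integral on $X'$ is bounded, because $\SL_1(D)(F)$ is compact and has no other pure inner form. So this function has no transfer.

\begin{thebibliography}{Les25}

\bibitem[Aiz13]{Aizenbud} A.~Aizenbud, \emph{A partial analog of the integrability theorem for distributions on $p$-adic spaces and applications}, Israel J. Math. \textbf{193} (2013).

\bibitem[AG09]{AG} A.~Aizenbud and D.~Gourevitch, \emph{Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet--Rallis's theorem}, Duke Math. J. \textbf{149} (2009).

\bibitem[BP21]{BP} R.~Beuzart-Plessis, \emph{A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. \textbf{170} (2021).

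\bibitem[Bor93]{Borovoi} M.~Borovoi, \emph{Abelianization of the second nonabelian Galois cohomology}, Duke Math. J. \textbf{72} (1993).

\bibitem[HL26]{HL} T.~Hameister and S.~Leslie, \emph{Relative Hitchin fibrations and endoscopy for unitary Friedberg--Jacquet varieties}, arXiv:2610.30366.

\bibitem[JR96]{JR} H.~Jacquet and S.~Rallis, \emph{Uniqueness of linear periods}, Compositio Math. \textbf{102} (1996).

\bibitem[KP03]{KP03} D.~Kazhdan and A.~Polishchuk, \emph{Generalization of a theorem of Waldspurger to nice representations}, The orbit method in geometry and physics, Progr. Math. \textbf{213} (2003); arXiv:math/0106245.

\bibitem[KP26]{KP26} D.~Kazhdan and A.~Polishchuk, \emph{$L^2$-property for algebraic stacks over local non-archimedean fields}, arXiv:2601.14557.

\bibitem[KV12]{KV} D.~Kazhdan and Y.~Varshavsky, \emph{On endoscopic transfer of Deligne--Lusztig functions}, Duke Math. J. \textbf{161} (2012).

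\bibitem[Kem78]{Kempf} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978).

\bibitem[Kot86]{Kot86} R.~Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. \textbf{275} (1986).

\bibitem[Kot88]{Kot88} R.~Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. \textbf{127} (1988).

\bibitem[Lan00]{Landvogt} E.~Landvogt, \emph{Some functorial properties of the Bruhat--Tits building}, J. Reine Angew. Math. \textbf{518} (2000).

\bibitem[Les22]{Les22} S.~Leslie, \emph{On the stabilization of relative trace formulae: descent and the fundamental lemma}, Adv. Math. \textbf{394} (2022).

\bibitem[Les24]{Les24} S.~Leslie, \emph{Symmetric varieties for endoscopic groups}, arXiv:2401.09156.

\bibitem[Les25]{Les25} S.~Leslie, \emph{The endoscopic fundamental lemma for unitary Friedberg--Jacquet periods}, Ann. of Math. \textbf{201} (2025).

\bibitem[LXZ25]{LXZ} S.~Leslie, J.~Xiao and W.~Zhang, \emph{Unitary Friedberg--Jacquet periods and their twists: relative trace formulas}, arXiv:2503.09664.

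\bibitem[Lun73]{Luna} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France \textbf{33} (1973).

\bibitem[MB89]{MB} L.~Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989).

\bibitem[MP94]{MP} A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. \textbf{116} (1994).

\bibitem[Ric82]{Richardson} R.~Richardson, \emph{Orbits, invariants, and representations associated to involutions of reductive groups}, Invent. Math. \textbf{66} (1982).

\bibitem[Sol63]{Solomon} L.~Solomon, \emph{Invariants of finite reflection groups}, Nagoya Math. J. \textbf{22} (1963).

\bibitem[Spr84]{Springer} T.~Springer, \emph{A purity result for fixed point varieties in flag manifolds}, J. Fac. Sci. Univ. Tokyo \textbf{31} (1984).

\bibitem[Thi06]{Thiele} C.~Thiele, \emph{Wave packet analysis}, CBMS Regional Conference Series \textbf{105}, Amer. Math. Soc., 2006.

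\bibitem[Wal97]{Wal} J.-L.~Waldspurger, \emph{Le lemme fondamental implique le transfert}, Compositio Math. \textbf{105} (1997).

\bibitem[Wei64]{Weil} A.~Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964).

\bibitem[Yun11]{Yun} Z.~Yun, \emph{The fundamental lemma of Jacquet and Rallis}, with an appendix by J.~Gordon, Duke Math. J. \textbf{156} (2011).

\bibitem[CZh15]{CZh} C.~Zhang, \emph{On the smooth transfer for Guo--Jacquet relative trace formulae}, Compos. Math. \textbf{151} (2015).

\bibitem[Zha14]{Zh14} W.~Zhang, \emph{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. \textbf{180} (2014).

\bibitem[Zha21]{Zh21} W.~Zhang, \emph{Weil representation and arithmetic fundamental lemma}, Ann. of Math. \textbf{193} (2021).

\end{thebibliography}
\end{document}
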